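\documentclass[runningheads]{llncs}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\ALG}{\mathrm{ALG}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\begin{document}
\title{Asymptotically Tight Bounds for Online Hypergraph Matching, With and Without Capacities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Asymptotically Tight Bounds for Online Hypergraph Matching}
\institute{}
\maketitle

\begin{abstract}
In online hypergraph matching, edges of size $k$ arrive in adversarial order and we must select many disjoint ones. Greedy is $\frac1k$-competitive, and the best published upper bound for randomized algorithms is about $\frac2k$. We show that no randomized algorithm beats $(1+e^{-c\sqrt{\ln k}})/k$, for an absolute constant $c>0$, even if it may discard edges that it has accepted. We then give every vertex a capacity $b$ and set $\Gamma=b(k^{1/b}-1)$. The optimal ratio is $\Theta(1/\Gamma)$ for all $k$ and $b$, and it is $(1+o(1))/\Gamma$ when $k\to\infty$ and $b/\ln\ln k\to\infty$.
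\end{abstract}

\section{Introduction}

Online bipartite matching \cite{KVV} is the basic model for assigning resources to agents who arrive over time. It assumes that one resource satisfies an agent. A traveler with a multi-leg itinerary, or a bidder in a combinatorial auction, instead needs a whole bundle. This leads to online hypergraph matching: bundles (edges) of at most $k$ resources arrive one by one, each is accepted or rejected on arrival, and the accepted bundles must be disjoint.

Accepting every edge that fits is $\frac1k$-competitive, which is optimal among deterministic algorithms. Tr\"obst and Udwani \cite{TU} proved that randomized algorithms cannot beat $\frac{2+o(1)}k$. They also showed that the optimal ratio of the fractional problem, which corresponds to very large capacities, is $\frac{1\pm o(1)}{\ln k}$. Their two results leave the following question.
\medskip

\noindent\emph{How much can randomization gain for large $k$, at unit capacity and at the capacities between the integral and the fractional problem?}
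\medskip

At unit capacity we remove the factor $2$. The remaining relative error is smaller than every fixed power of $1/\ln k$.
\medskip

\noindent\textbf{Theorem (Informal).} \emph{No randomized online algorithm has competitive ratio above $(1+e^{-c\sqrt{\ln k}})/k$, even with free disposal and unlimited running time.}
\medskip

For general capacity $b$ the answer is governed by
\[
\Gamma(k,b)=b\,(k^{1/b}-1),
\]
which equals $k-1$ at $b=1$ and decreases to $\ln k$ as $b\to\infty$.
\medskip

\noindent\textbf{Theorem (Informal).} \emph{With capacity $b$, the optimal competitive ratio is $\Theta(1/\Gamma)$. If $b$ grows faster than $\ln\ln k$, it is $(1+o(1))/\Gamma$, and a deterministic algorithm attains it.}
\medskip

We do not determine the exact second-order term for $b=1$, or the leading constant for $2\le b=O(\ln\ln k)$.

\section{Model}

Edges are sets of at most $k$ resources (vertices) and arrive in an order fixed by an oblivious adversary. Adding private resources makes an instance $k$-uniform. We write $\ALG$ for the number of edges that an algorithm holds at the end and $\OPT$ for the size of a maximum integral matching. The algorithm is $\alpha$-competitive if $\bbE[\ALG]\ge\alpha\,\OPT$ on every instance. Edge arrival is a special case of the vertex arrival model of \cite{TU}, so our upper bounds hold there too.

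With \emph{free disposal}, the algorithm may discard accepted edges at any time. The edges it holds must always be disjoint, and a rejected or discarded edge is lost forever.

With \emph{capacity} $b$, each resource may lie in up to $b$ selected edges, both for the algorithm and for $\OPT$. The same edge may arrive several times, and each copy can be selected once. There is no disposal in this version.

\subsection{Related Work}

The closest work is that of Tr\"obst and Udwani \cite{TU}. Their instance has phases with two indistinguishable edges, a red one that later edges avoid and a blue one that later edges meet. We keep this pattern. Borst, Kashaev and Koh \cite{BKK} gave a simpler construction with the bound $(2-2^{1-k})/k$ for vertex arrivals. For $k=2$ greedy is optimal, as shown by Gamlath et al.\ \cite{GKMSW} without disposal and by Assadi, Jiang and Xiang \cite{AJX} with it.

Instances that force an algorithm to commit to one of many groups are familiar from prophet inequalities \cite{KW}. Fotakis, Platanos and Tolias \cite{FPT} use a capacitated version for buyers with values. Our algorithm for capacities is the exponential pricing rule of Awerbuch, Azar and Plotkin \cite{AAP} (see also \cite{BN}); the new part is the matching upper bound. Its constant-factor form adapts the integrality gap example for column-sparse packing in \cite{BKNS}.

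Two further tools are borrowed. We prescribe cyclotomic classes of differences as in Wilson's construction of designs \cite{Wilson}, using Weil's bound as in \cite{CJ}. Our last gadget is a random superimposed code of the kind used in group testing \cite{KS}.

\section{Integral Matchings}

All our upper bounds use the following standard fact.

\begin{lemma}[Yao's Principle]\label{lem:yao}
Suppose that, for some distribution over instances, every deterministic algorithm has $\bbE[\ALG]\le\alpha\,\bbE[\OPT]$. Then no randomized algorithm has competitive ratio above $\alpha$.
\end{lemma}

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that, for all sufficiently large $k$, no randomized algorithm for $k$-uniform online hypergraph matching with free disposal has competitive ratio above $(1+e^{-c\sqrt{\ln k}})/k$.
\end{theorem}

The factor $2$ in \cite{TU} arises because a chosen edge is red with probability $\frac12$. We offer many groups of edges in each phase and color only one group red. Each later edge must then meet far more than $k$ blue edges, so resources have to be shared widely. At the same time, almost every resource of an early blue edge has to end up in a different red edge.

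We first build a random skeleton that has these properties on average, up to an error $\eps$. A finite field then turns the averages into exact intersections. This multiplies the edge size by $(1/\eps)^{O(D)}$, where $D$ is the number of earlier commitments that a point of the skeleton must respect. The purpose of the first gadget is to achieve $D=O(\ln(1/\eps))$, which gives $\ln k=O(\ln^2(1/\eps))$.

\subsection{Covering Schemes}

The groups of a phase are indexed by a set $V$ of \emph{labels}. A point of the skeleton will commit to whole subsets of $V$. Once the red label $r$ is known, the subsets that avoid $r$ must still cover the other labels with little waste.

\begin{definition}
A \emph{covering scheme with load $\Lambda$} on $V$ consists of a finite set of \emph{states}, each carrying a partition of $V$, a probability distribution $\mu$ on the states, and a random set $\calC_r$ of pieces for each $r\in V$. A \emph{piece} is a pair $(\sigma,P)$, where $P$ is a part of the state $\sigma$; we also treat it as the set $P$. We require that the pieces in $\calC_r$ always have union $V\setminus\{r\}$, and that
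\[
\Pr[(\sigma,P)\in\calC_r]\in\{0,\ \Lambda\mu(\sigma)\}\qquad\text{for every piece }(\sigma,P).
\]
A piece for which this probability is positive is \emph{$r$-relevant}.
\end{definition}

\begin{lemma}\label{lem:scheme}
There is a constant $C_0$ with the following property. Let $Q$ be a power of two with $2\le Q\le m$, and let $1+4/Q^2\le\Lambda\le m$. Then there is a covering scheme with load $\Lambda$ such that
\begin{enumerate}
\item[(i)] $m\le|V|\le m^{C_0}$, and $\mu(\sigma)\ge m^{-C_0}$ for every state $\sigma$;
\item[(ii)] $|\calC_r|\le Q^2+C_0Q\ln m$ for every $r$;
\item[(iii)] for every $r$, each state has at most $C_0Q^4\ln m$ pieces that are $r$-relevant.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $n=\lceil\log_Qm\rceil$, so that $m\le Q^n\le m^2$. Put $\ell(d)=2+\lceil\log_Q(n/d)\rceil$ for $d\in[n]$, and $\ell=\ell(1)$. Let $V=\bbF_Q^n\oplus\bbF_Q^\ell$. Write $e_1,\dots,e_n$ for the standard basis of the first summand, and $U_j$ for the span of the first $j$ coordinates of the second.

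We draw a chain of subspaces $0=W_0\subset\dots\subset W_L$ with $\dim W_i=i$ and $L=n+\ell-2$.
\begin{itemize}
\item For $i<n$, there are $d=n-i$ indices in $[n]$ not used so far. Choose such an index $a$ and a vector $u\in U_{\ell(d)}$ uniformly, and set $W_{i+1}=W_i+\langle e_a+u\rangle$.
\item For $i\ge n$, choose $W_{i+1}$ uniformly among the subspaces of dimension $i+1$ that contain $W_i$.
\end{itemize}
The state at level $i\le n$ is the \emph{unordered} set of triples $(a,\ell(d),u)$ drawn so far. The state at level $i>n$ is the state at level $n$ together with $W_i$. A state at level $i$ carries the partition of $V$ into cosets of $W_i$.

Given the state at level $i<L$, the space $W_{i+1}$ is uniform over some number $N_i$ of possibilities. For $i<n$, different pairs $(a,u)$ give different spaces, because $W_i$ projects injectively onto the span of the used basis vectors. Hence $N_i=dQ^{\ell(d)}\ge nQ^2$. For $n\le i<L$ we have $Q^{n+\ell-i-1}\le N_i\le Q^\ell$. Therefore
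\[
\sum_{i<L}\frac1{N_i}\le\frac1{Q^2}+\sum_{j\ge2}\frac1{Q^j}\le\frac3{Q^2},
\qquad\text{and}\qquad N_i\le nQ^3.
\]
Put $N_L=1$, and let $\mu(\sigma)=\Pr[\sigma]/(\Lambda N_i)$ for a state $\sigma$ at level $i$. This leaves mass at least $1/(\Lambda Q^2)$, which we give to one extra state with the partition $\{V\}$.

Let $\calC_r$ consist of the cosets of $W_L$ that avoid $r$ and, for each $i<L$, the cosets of $W_i$ inside $r+W_{i+1}$ that avoid $r$. Each coset is paired with the state of the chain at its level. These sets partition $V\setminus\{r\}$. For $i<L$, a coset $z+W_i$ that avoids $r$ is used exactly when $W_{i+1}=W_i+\langle z-r\rangle$. Given the state, this has probability $0$ or $1/N_i$. So we have a covering scheme with load $\Lambda$.

We have $|\calC_r|=Q^2-1+L(Q-1)$ and $L=O(n)=O(\ln m)$, which gives (ii). A state has at most $Q^2-1$ or $(Q-1)N_i$ relevant pieces, which gives (iii).

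For (i), note that $|V|=Q^{O(n)}=m^{O(1)}$. By symmetry, all states of one level are equally likely, so it suffices to count them. Since $n^n/n!\le e^n$, we have $\sum_d\ell(d)\le5n$. A state at a level $i\le n$ assigns a length to each index, with length zero for unused indices, in at most $\binom{6n}{n}$ ways. It then has at most $Q^{5n}$ choices for the vectors $u$. A higher level adds a subspace of $V/W_n$, with at most $Q^{\ell^2}=Q^{O(n)}$ choices. Thus each level has $m^{O(1)}$ states, and $\mu(\sigma)\ge m^{-O(1)}$.
\qed
\end{proof}

\subsection{The Skeleton}

Let $\eps$ be sufficiently small, with $1/\eps$ an integer, and set
\[
\lambda=\ln(1/\eps),\qquad K=\eps^{-4},\qquad T=(1-\eps)K,\qquad m=\eps^{-5}.
\]
For each phase $t\in[T]$, let
\[
x_t=\eps+\frac{t-1}K,\qquad \rho_t=\frac1{K-t+1},\qquad \Lambda_t=(1+\eps)K\rho_t.
\]
Let $Q_t$ be the least power of two with $Q_t^2\ge4/x_t$. Then $4\le Q_t^2\le16/x_t$ and $1+4/Q_t^2\le1+x_t\le\Lambda_t\le m$. Lemma~\ref{lem:scheme} therefore gives a scheme on a set $V_t$ with distribution $\mu_t$ and load $\Lambda_t$. Let $h_t$ be its bound in (ii). Comparing sums with integrals gives
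\begin{equation}\label{eq:h}
\frac1K\sum_{t\le T}h_t\le\frac1K\sum_{t\le T}\Big(\frac{16}{x_t}+\frac{4C_0\ln m}{\sqrt{x_t}}\Big)=O(\lambda).
\end{equation}

A \emph{skeleton} is a set $Z$ of points together with, for each $z\in Z$ and $t\in[T]$, a set $A_t(z)$ of pieces of the $t$-th scheme, all from one state. In particular these pieces are disjoint. Fix \emph{red labels} $r_t\in V_t$ for $t\in[T]$. We use three notions, each depending only on $r_1,\dots,r_{t-1}$.
\begin{itemize}
\item A point $z$ is \emph{alive} at $t$ if, for all $w<t$, no piece of $A_w(z)$ contains $r_w$.
\item Its \emph{memory} at $t$ consists of the $r_w$-relevant pieces of $A_w(z)$, over all $w<t$.
\item It is \emph{usable} at $t$ if it is alive and its memory has at most $D$ elements.
\end{itemize}
Here $D=\lceil C_1\lambda\rceil$, with $C_1$ chosen in the next proof.

\begin{lemma}\label{lem:skeleton}
There are constants $C_1,C_2$ such that, for every integer $M\ge\eps^{-C_2}$, some skeleton satisfies the following for all choices of red labels.
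\begin{enumerate}
\item[(a)] For each $t$ and $f\in V_t$, at most $(1+7\eps)KM$ points alive at $t$ have a piece in $A_t(z)$ that contains $f$.
\item[(b)] Let $w<t$, let $(\sigma,P)$ be an $r_w$-relevant piece of phase $w$, and let $(\sigma',P')$ be any piece of phase $t$. At least $(1+\eps)M\Lambda_w\mu_w(\sigma)\mu_t(\sigma')$ points usable at $t$ have $(\sigma,P)\in A_w(z)$ and $(\sigma',P')\in A_t(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $\lceil(1+5\eps)K^2M\rceil$ points. Independently for each $z$ and $t$, draw a state from $\mu_t$, and put each of its pieces into $A_t(z)$ independently with probability $\rho_t$.

Fix the red labels. A point survives phase $u$ with probability $1-\rho_u$. This event is independent of the state drawn and of the choices for the pieces that avoid $r_u$. The point is thus alive at $t$ with probability $\prod_{u<t}(1-\rho_u)=1/(K\rho_t)$. So the count in (a) has mean $|Z|/K\le(1+6\eps)KM$.

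For (b), a point is alive at $t$ and has both pieces with probability
\[
\frac{\rho_w\,\mu_w(\sigma)\mu_t(\sigma')}{K}=\frac{\Lambda_w\mu_w(\sigma)\mu_t(\sigma')}{(1+\eps)K^2}.
\]
Condition on this event. For $u<t$, let $X_u$ be the number of $r_u$-relevant pieces in $A_u(z)$. These variables remain independent, and only the law of $X_w$ changes.

Let $R(\tau)$ be the number of $r_u$-relevant pieces of a state $\tau$ of phase $u$. Since $\rho_u\le\eps^3$ and $Q_u^4\le256\eps^{-2}$, Lemma~\ref{lem:scheme}(iii) gives $\rho_uR(\tau)\le1$. The definition of a scheme gives $\sum_\tau\Lambda_u\mu_u(\tau)R(\tau)=\bbE|\calC_{r_u}|\le h_u$. So for $u\ne w$,
\[
\bbE[2^{X_u}]=\sum_\tau\mu_u(\tau)(1+\rho_u)^{R(\tau)}\le1+\frac{2\rho_uh_u}{\Lambda_u}\le e^{2h_u/K}.
\]
For $u=w$ we have $\bbE[2^{X_w}]\le2(1+\rho_w)^{R(\sigma)}\le2e$. By \eqref{eq:h} and Markov's inequality, the memory has more than $D$ elements with probability at most $2^{-D}e^{O(\lambda)}$. This is at most $\eps$ for a suitable $C_1$. Hence the count in (b) has mean at least
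\[
\frac{(1+5\eps)(1-\eps)}{1+\eps}\,M\Lambda_w\mu_w(\sigma)\mu_t(\sigma')\ge(1+2\eps)M\Lambda_w\mu_w(\sigma)\mu_t(\sigma').
\]

All these counts are binomial, with mean at least $Mm^{-2C_0}$. By the Chernoff bound, each deviates from its mean by more than an $\eps/2$ fraction with probability at most $2\exp(-\eps^2Mm^{-2C_0}/12)$. Over all choices of red labels there are at most $m^{C_0T+O(1)}$ counts. A union bound completes the proof if $C_2$ is large enough.
\qed
\end{proof}

\subsection{From Averages to Intersections}

We enlarge $C_2$ if necessary, so that $M\ge Tm^{C_0}$ and $M>D$. Let $q\ge M^{2D+4}$ be a prime power with $M\mid q-1$. Let $H$ be the subgroup of index $M$ in $\bbF_q^*$, and let $H_1,\dots,H_M$ be its cosets.

We use Weil's bound \cite[Theorem 5.41]{LN}. Let $\chi$ be a multiplicative character of order $M$, with $\chi(0)=0$. If a monic polynomial $F$ has $d$ distinct roots and is not an $M$-th power, then $|\sum_{\alpha\in\bbF_q}\chi(F(\alpha))|\le(d-1)\sqrt q$. The following consequence is standard.

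\begin{lemma}\label{lem:weil}
Let $\alpha_1,\dots,\alpha_d\in\bbF_q$ be distinct, with $d\le D$, and let $j_1,\dots,j_d\in[M]$. More than $M$ elements $\alpha$ satisfy $\alpha-\alpha_i\in H_{j_i}$ for all $i$.
\end{lemma}

\begin{proof}
Choose $g_i\in H_{j_i}$, and sum
\[
\prod_{i=1}^d\frac1M\Big(1+\sum_{a=1}^{M-1}\chi\big((\alpha-\alpha_i)/g_i\big)^a\Big)
\]
over $\alpha\in\bbF_q$. The product is the indicator of our conditions, except at the $d$ points $\alpha_i$, where it lies in $[0,1]$. When we expand it, the constant term contributes $q/M^d$. By Weil's bound, the other terms contribute at most $D\sqrt q$ in absolute value altogether. So the count is at least $q/M^D-D\sqrt q-D\ge(M^2-D)\sqrt q-D>M$.
\qed
\end{proof}

\begin{lemma}\label{lem:sets}
For every choice of red labels there are sets $S(t,f,i)$, for $t\in[T]$, $f\in V_t$ and $i\in\bbF_q$, such that:
\begin{enumerate}
\item[(a)] the sets of phase $t$ depend only on $r_1,\dots,r_{t-1}$;
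\item[(b)] each set has at most $(1+9\eps)Kq$ elements;
\item[(c)] the $Tq$ sets $S(t,r_t,i)$ are pairwise disjoint;
\item[(d)] if $w<t$ and $e\ne r_w$, then $S(w,e,i)$ meets $S(t,f,i')$ for all $f,i,i'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a skeleton from Lemma~\ref{lem:skeleton}. The resources are the triples $(z,x,y)\in Z\times\bbF_q\times(H\cup\{0\})$. In phase $t$ we give a \emph{slope} in $\bbF_q$ to every piece of $A_t(z)$, for every $z$ alive at $t$. All slopes at one point, over all phases, will be distinct. We put $(z,x,y)$ into $S(t,f,i)$ if $z$ is alive at $t$, some piece of $A_t(z)$ contains $f$, and its slope $\alpha$ satisfies
\[
x+\alpha y=i.
\]
Each set has at most $(1+7\eps)KM(|H|+1)\le(1+9\eps)Kq$ elements, which is (b). At most one piece of $A_t(z)$ contains $r_t$, so the sets $S(t,r_t,i)$ of one phase are disjoint. Their points are not alive in later phases, which gives (c).

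We now choose the slopes of phase $t$. For each $w<t$, draw pairs $(\calC^j,\sigma^j)$ for $j\in[M]$. Here $\calC^j$ is a copy of the random cover $\calC_{r_w}$ of phase $w$, the state $\sigma^j$ has law $\mu_t$, and all draws are independent. For an $r_w$-relevant piece $(\sigma,P)$ and a state $\sigma'$ of phase $t$, the set
\[
\{j\in[M]:(\sigma,P)\in\calC^j,\ \sigma^j=\sigma'\}
\]
has expected size $M\Lambda_w\mu_w(\sigma)\mu_t(\sigma')$. By the same Chernoff and union bounds as before, there is an outcome in which none of these sizes exceeds $1+\eps$ times its mean. Fix such an outcome, depending only on $w$, $t$ and $r_w$.

For each such $(\sigma,P)$ and each piece $(\sigma',P')$ of phase $t$, Lemma~\ref{lem:skeleton}(b) lets us assign \emph{distinct} usable points having both pieces to the indices $j$ in this set. At the point assigned to $j$ we demand that
\begin{equation}\label{eq:demand}
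\text{slope of }(\sigma',P')-\text{slope of }(\sigma,P)\in H_j.
\end{equation}
A piece of $A_t(z)$ receives at most one demand for each element of the memory of $z$, and it receives none unless $z$ is usable. So it receives at most $D$ demands, and they refer to distinct earlier slopes. A point has at most $Tm^{C_0}\le M$ pieces in total. By Lemma~\ref{lem:weil}, we can therefore choose the slopes one at a time, meeting all demands and keeping them distinct. These choices use only $r_1,\dots,r_{t-1}$, which gives (a).

For (d), choose $j$ with $i'-i\in H_j\cup\{0\}$. Some piece of $\calC^j$ contains $e$, and some piece of $\sigma^j$ contains $f$. Let $z$ be the point assigned to $j$ for these two pieces, and let $\alpha,\alpha'$ be their slopes at $z$. By \eqref{eq:demand}, $y=(i'-i)/(\alpha'-\alpha)$ lies in $H\cup\{0\}$. The resource $(z,i-\alpha y,y)$ belongs to both sets.
\qed
\end{proof}

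\subsection{The Hard Instance}

If the sets $S(t,f,i)$ themselves arrived, an algorithm could take all $q$ sets with one label. We prevent this by hiding each set among many candidates.

\begin{proof}[of Theorem~\ref{thm:main}]
\emph{Parameters.} Let $1/\eps=\lceil e^{c'\sqrt{\ln k}}\rceil$ for a small constant $c'>0$. Put $s=2D+4$, $X=k/((1+10\eps)K)$ and $Y=X^{1/s}$. Then $\ln Y=\Omega(\lambda/c'^2)$, with an absolute implied constant once $k$ is large. So for small enough $c'$ we have $Y\ge4\eps^{-C_2}$ and $Y\ge(s/\eps)^3$.

For all large $Y$ there is a prime $p\in[Y-Y^{0.525},Y]$ \cite{BHP}. Set $M=p-1$ and $q=p^s$. These satisfy the assumptions above. Since $p\ge(1-\eps/s)Y$, we also have $(1-\eps)X\le q\le X$. Finally, put
\[
J=\lceil Tm^{C_0}q\rceil,\qquad G=J/\eps,\qquad h=\lceil\log_2(qJG/\eps)\rceil=O(\ln k)=O(\lambda^2).
\]

\smallskip\noindent\emph{The instance.} Draw the red labels $r_t\in V_t$ independently and uniformly. Phase $t$ consists of one \emph{group} for each $f\in V_t$. Each group consists of one \emph{round} for each $i\in\bbF_q$, in a fixed order, so there are at most $J$ rounds in total. In each round $G$ edges arrive. Afterwards one of them is \emph{marked}, uniformly at random.

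An edge in round $i$ of group $f$ in phase $t$ has three parts.
\begin{enumerate}
\item The set $S(t,f,i)$.
\item The line $x+fy=i$ in a copy of $\bbF_q^2$ private to the phase. Here we identify $V_t$ with a subset of $\bbF_q$.
\item Some \emph{inner} resources $v(i',a,\xi)$ private to the group, where $i'\in\bbF_q$, $a\in[h]$ and $\xi\in[2q]$. The edge takes all $v(i,a,\xi)$. For each later round $i'$ and each $a$, it also takes one $v(i',a,\xi)$, with $\xi$ chosen independently and uniformly. It then omits every inner resource that lies in an earlier marked edge.
\end{enumerate}
Its size is at most $(1+9\eps)Kq+q+3qh\le(1+10\eps)Kq\le k$.

The marked edges of the red groups are pairwise disjoint. For the first part this is Lemma~\ref{lem:sets}(c), for the second it holds because the lines of a group are parallel, and for the third it follows from the omission rule. Hence
\[
\OPT\ge Tq\ge\frac{(1-\eps)^2}{1+10\eps}\,k.
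\]

\smallskip\noindent\emph{The algorithm's value.} Call an unmarked edge \emph{unlucky} if it is disjoint from an edge of a later round $i'$ of its group. For each $a$, the resource $v(i',a,\xi)$ that it chose lies in it and in all edges of round $i'$, unless a marked edge of a round before $i'$ made the same choice. Condition on the marks and on the choices of the marked edges. There are fewer than $q$ such edges, so a collision has probability at most $\frac12$, independently for each $a$. The expected number of unlucky edges is thus at most $JG\cdot q2^{-h}\le\eps$.

Call an edge \emph{ordinary} if it is neither marked nor unlucky. Edges of the same round meet, and so do edges from different groups of one phase, since their lines cross. So any two ordinary edges of one phase meet. By Lemma~\ref{lem:sets}(d), any two ordinary edges outside the red groups also meet.

Fix a deterministic algorithm with free disposal. Apart from unlucky edges, its final matching contains the following.
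\begin{itemize}
\item At most one ordinary edge outside the red groups.
\item At most one ordinary edge from the red group of each phase $t$. The algorithm must hold this edge at the end of phase $t$. At that moment, all the edges of phase $t$ that it holds lie in one group, and $r_t$ is independent of everything it has seen. So the expected number of such edges is at most $T/m\le\eps$.
\item Marked edges. At the end of a round the algorithm holds at most one edge of that round, and the mark is independent of everything it has seen. So their expected number is at most $J/G=\eps$.
\end{itemize}
Thus $\bbE[\ALG]\le1+3\eps$. By Lemma~\ref{lem:yao}, the competitive ratio is at most
\[
\frac{(1+3\eps)(1+10\eps)}{(1-\eps)^2k}\le\frac{1+16\eps}k.
\]
The theorem follows with $c=c'/2$.
\qed
\end{proof}

\section{Capacities}

We now give every resource capacity $b$ and write $\Gamma=\Gamma(k,b)$. The notation of this section is independent of the previous one.

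\begin{theorem}\label{thm:cap}
For all $k\ge2$ and $b\ge1$, the optimal competitive ratio of randomized algorithms is $\Theta(1/\Gamma)$, with absolute implied constants. If $k\to\infty$ and $b/\ln\ln k\to\infty$, it is $(1+o(1))/\Gamma$. Both bounds are attained by deterministic algorithms.
\end{theorem}

The theorem follows from the three lemmas below. They use the fact that $\Gamma$ is insensitive to moderate changes in $k$: for $|z|\le b$,
\begin{equation}\label{eq:stable}
\left|\frac{\Gamma(ke^z,b)}{\Gamma(k,b)}-1\right|\le2|z|\Big(\frac1b+\frac1{\ln k}\Big).
\end{equation}
Indeed, with $u=(\ln k)/b$, the left side equals $|e^{z/b}-1|\,e^u/(e^u-1)$, and $e^u/(e^u-1)\le1+1/u$.

\begin{lemma}[after \cite{AAP}]
There is a deterministic algorithm with $\OPT\le O(\Gamma)\,\ALG$. If $k\to\infty$ and $b/\ln\ln k\to\infty$, there is one with $\OPT\le(1+o(1))\,\Gamma\,\ALG$.
\end{lemma}

\begin{proof}
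Let $A\ge1$ and $\theta=(1+Ak)^{1/b}$. A resource that lies in $j$ accepted edges has price $(\theta^j-1)/(Ak)$. Accept an edge if the prices of its resources sum to less than $1$. A full resource has price $1$, so capacities are respected.

Each acceptance raises the sum of all prices by at most $(\theta-1)(1+1/A)$. Every rejected edge has final price at least $1$, and $\OPT$ uses each resource at most $b$ times. Hence
\[
\OPT\le\big(1+b(\theta-1)(1+1/A)\big)\ALG.
\]
Now apply \eqref{eq:stable} and $\Gamma\ge\ln k$, with $A=1$ for the first claim and $A=\ln k$ for the second.
\qed
\end{proof}

A simple instance already matches this up to a constant factor.

\begin{lemma}
No randomized algorithm has competitive ratio above $4e/\Gamma$.
\end{lemma}

\begin{proof}
The resources are the subsets of $[n]$ of size at most $b+1$. In step $t\in[n]$ we present $b$ copies of the edge consisting of all resources that contain $t$ and no earlier red index. We then color $t$ red or blue by a fair coin.

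Red edges are disjoint, so $\bbE[\OPT]\ge bn/2$. Any $b+1$ blue copies share a resource, namely their set of indices, so an algorithm accepts at most $b$ blue copies. Each accepted copy turns out blue with probability $\frac12$. Thus $\bbE[\ALG]\le2b$, and the ratio is at most $4/n$.

An edge has at most $\sum_{j\le b}\binom{n-1}j$ resources. If $b\le\ln k$, take $n=1+\lfloor bk^{1/b}/e\rfloor$. Then $n-1\ge b$, and the sum is at most $(e(n-1)/b)^b\le k$. If $b>\ln k$, take $n=1+\lfloor\log_2k\rfloor$, and note that $\Gamma\le(e-1)\ln k$. In both cases $n\ge\Gamma/e$.
\qed
\end{proof}

To obtain the sharp constant, we make red edges rare and replace the system of all subsets by a random one.

\begin{lemma}
If $k\to\infty$ and $b/\ln\ln k\to\infty$, no randomized algorithm has competitive ratio above $(1+o(1))/\Gamma$.
\end{lemma}

\begin{proof}
Set
\[
L=\lceil\ln^2k\rceil,\quad \beta=\min(b,L),\quad s=\beta+1,\quad g=2L,\quad B=gs,\quad d=\lceil\sqrt{\ln k}\,\rceil.
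\]
Let $R=\lfloor((k/L^4)^{1/\beta}-1)B\rfloor$ and $\theta=1+R/B$, so that $\theta^\beta\le k/L^4$. By \eqref{eq:stable},
\begin{equation}\label{eq:R}
\beta R/B=(1-o(1))\,\Gamma(k,\beta)=(1-o(1))\,\Gamma(k,b).
\end{equation}
The second equality holds because, if $b>L$, both values of $\Gamma$ are $(1+o(1))\ln k$.

\smallskip\noindent\emph{The instance.} Let $\pi=s/(R+B)=1/(g\theta)$, and take $\lfloor k/(2\pi)\rfloor\ge kg\theta/4$ resources. There are $R$ phases with $d$ candidates each. Every candidate draws a set that contains each resource independently with probability $\pi$. We remove from this set the resources of earlier red edges, truncate it to size $k$ if necessary, and present $b$ copies. At the end of each phase one of its candidates is colored red, uniformly at random, and the others blue.

Red edges are disjoint, so $\OPT\ge bR$. There are $Rd=k^{O(1)}$ candidates, so a truncation occurs with probability at most $k^{O(1)}e^{-k/6}$.

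\smallskip\noindent\emph{Overloaded resources.} Fix the colors and a multiset of $B$ blue candidates. Call a resource a \emph{witness} if it lies in no set drawn by a red candidate, and in at least $s$ of the sets drawn by the multiset, counted with multiplicity.

For a fixed resource, each distinct candidate of the multiset gives a coin of bias $\pi$, which we weight by its multiplicity. Add independent coins of weight zero until there are exactly $B$ coins. Their total weight is $B$. The resource avoids all red sets, and exactly $s$ of the $B$ coins succeed, with probability
\[
\binom Bs\pi^s(1-\pi)^{R+B-s}\ge\frac{B^s}{4\,s!}\,\pi^se^{-s}\ge\frac{\theta^{-s}}{4e\sqrt s}.
\]
Here we used $(1-1/g)^s\ge\frac14$, $B\pi=s/\theta$ and $s!\le e\sqrt s\,(s/e)^s$.

Given this event, the successful coins form a uniformly random $s$-set. Every partition of the coins into $g$ sets of size $s$ has a part of weight at least $s$. Averaging over partitions, a random $s$-set has weight at least $s$ with probability at least $1/g$. The expected number of witnesses is therefore at least
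\[
\frac{kg\theta}4\cdot\frac{\theta^{-s}}{4eg\sqrt s}=\frac{k\theta^{-\beta}}{16e\sqrt s}\ge L^3.
\]
Resources are independent, so there is no witness with probability at most $e^{-L^3}$. There are at most $(Rd)^B=e^{O(L^{5/2})}$ multisets. Thus, except with probability $k^{-\omega(1)}$, no truncation occurs and every multiset has a witness.

\smallskip\noindent\emph{The algorithm's value.} Assume this good event, and suppose that the algorithm accepts $a_\gamma$ copies of each blue candidate $\gamma$. The multiplicities $\lfloor a_\gamma\beta/b\rfloor$ put load at most $\beta<s$ on every resource, so they sum to less than $B$. If $b=\beta$, then $\sum_\gamma a_\gamma<B$. Otherwise $\beta=L$ and $R/B=O(1/\ln k)$, so
\[
\sum_\gamma a_\gamma\le\frac b\beta(B+Rd)=(1+o(1))\frac{bB}\beta.
\]
The bad event adds at most $bRd\,k^{-\omega(1)}=o(b)$ in expectation. Each accepted copy turns out blue with probability $1-1/d$, so $\bbE[\ALG]\le(1+o(1))\,bB/\beta$. Since $\OPT\ge bR$, the claim follows from \eqref{eq:R} and Lemma~\ref{lem:yao}.
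\qed
\end{proof}

\section{Conclusion}

For large $k$, randomization and free disposal together improve on greedy by a factor of at most $1+e^{-c\sqrt{\ln k}}$. The ratio $1/(b(k^{1/b}-1))$ is asymptotically optimal both at $b=1$ and for $b\gg\ln\ln k$, and it is optimal up to a constant factor in between.

We give no algorithm that matches the error term of Theorem~\ref{thm:main}. In particular, we leave open whether the upper bound can be lowered to $(1+k^{-c})/k$. Our construction pays a factor polynomial in $1/\eps$ for each of $O(\ln(1/\eps))$ remembered pieces, and a polynomial error term would require a polynomial cost in total. The leading constant for fixed $b\ge2$ also remains open.

\end{document}
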